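\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ra}{{\rm Ra}}
\newcommand{\ep}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Dynamo action of Rayleigh--B\'enard convection\\ without rotation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider an electrically conducting Boussinesq fluid heated from below between two stress--free plates. There is no rotation, no imposed shear and no imposed magnetic flux. For arbitrary thermal and magnetic Prandtl numbers and every sufficiently large Rayleigh number, we construct a convective flow that amplifies magnetic fields exponentially. For almost all of these parameters, the full magnetohydrodynamic system has a smooth solution whose magnetic energy is positive and periodic in time. The proof rests on homogenization of the induction equation. A mirror symmetry prevents any growth at first order, but it leaves a Jordan block, which is destabilized by the second order terms.
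\end{abstract}

\section{Introduction}

We ask whether buoyancy alone can maintain a magnetic field in a plane layer of conducting fluid heated from below. Points of the layer are written $(x,z)$, with $x\in\R^2$ and $0<z<1$. The velocity $u=(u_h,w)$, the deviation $\theta$ of the temperature from the linear profile, and the magnetic field $B=(B_h,B_z)$ obey the Boussinesq equations of magnetohydrodynamics, see Chandrasekhar \cite{Ch}:
\begin{align}
\partial_t u+u\cdot\nabla u+\nabla P&=\Delta u+\Ra\,\theta e_z+B\cdot\nabla B, & \Div u&=0,\label{i1}\\
\sigma(\partial_t\theta+u\cdot\nabla\theta)&=\Delta\theta+w,\label{i2}\\
\partial_tB&=\curl(u\times B)+\eta\Delta B, & \Div B&=0.\label{i3}
\end{align}
Here $\Ra$ is the Rayleigh number, $\sigma$ the Prandtl number and $1/\eta$ the magnetic Prandtl number.

\subsection{Boundary conditions}

The plates are stress--free, isothermal and perfectly conducting:
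\begin{equation}\label{i4}
w=\theta=B_z=0,\qquad \partial_zu_h=\partial_zB_h=0\qquad\mbox{for } z=0,1.
\end{equation}
All fields are periodic with respect to a lattice in $\R^2$, and $\av{\cdot}$ denotes the mean over a period cell. The quantities $\av{u_h}$ and $\av{B_h}$ are conserved, and we require
\begin{equation}\label{i5}
\av{u_h}=\av{B_h}=0.
\end{equation}
The second condition excludes a trapped magnetic flux. In particular, $B$ decays exponentially if the fluid is at rest.

\subsection{Dynamo solutions}

A \emph{convective wave} is a smooth solution of (\ref{i1}--\ref{i5}) with $B=0$ that depends only on $(x-vt,z)$, for some $v\in\R^2$. It is a \emph{kinematic dynamo} if the linear equation \eqref{i3}, with this velocity and the conditions \eqref{i4}, \eqref{i5}, has an exponentially growing solution.

A \emph{self--sustained dynamo} is a smooth solution of (\ref{i1}--\ref{i5}), defined for all $t\in\R$, such that
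\begin{equation}\label{i6}
(u,\theta,B)(t+T,x,z)=(u,\theta,B)(t,x-x_0,z),\qquad \min_{t}\av{|B(t)|^2}>0
\end{equation}
for some $T>0$ and $x_0\in\R^2$.

\subsection{Main result}

\begin{Theorem}\label{T1}
For every compact set $\mathcal K\subset(0,\infty)^2$ there is a number $\Ra_0$ with the following properties.
\begin{enumerate}
\item[(a)] For every $(\sigma,\eta,\Ra)\in\mathcal K\times(\Ra_0,\infty)$ there is a lattice of periods for which (\ref{i1}--\ref{i5}) has a convective wave that is a kinematic dynamo.
\item[(b)] For almost every $(\sigma,\eta,\Ra)\in\mathcal K\times(\Ra_0,\infty)$ there is a lattice of periods for which (\ref{i1}--\ref{i5}) has a self--sustained dynamo.
\end{enumerate}
\end{Theorem}

Arbitrarily small magnetic Prandtl numbers are allowed. The theorem concerns existence only. The horizontal periods are chosen in the construction, the flows have many cells across the layer, and no stability is claimed.

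The classical asymptotic theories of convective dynamos use a second ingredient besides buoyancy. This is rapid rotation in Childress and Soward \cite{CS}, \cite{So}, and an added shear flow in Busse \cite{Bu}. For the non--rotating layer the evidence has been numerical, see Meneguzzi and Pouquet \cite{MP}, Cattaneo \cite{Ca} and Podvigina \cite{Po}. Rigorous results are available for prescribed velocities, from Roberts \cite{Ro} to the fast dynamo of Coti Zelati, Sorella and Villringer \cite{CSV}. Nonlinear magnetic instability has been proved for mechanically driven flows by G\'erard-Varet \cite{GV} and by Navarro-Fern\'andez and Villringer \cite{NV}. We know of no earlier proof of either part of Theorem \ref{T1}, for any value of the parameters.

The expansion in the Bloch wave vector used below goes back to Roberts \cite{Ro}. The closest idea is due to Andrievsky, Chertovskih and Zheligovsky \cite{ACZ}. They found, by multiscale expansions and computation, that an $\alpha$--effect with purely imaginary eigenvalues can produce negative eddy diffusivity near the directions in which these eigenvalues coincide. We work in such a direction, where a wave vector $K$ yields a growth rate of order $|K|^{3/2}$. This rate beats Ohmic diffusion for small $K$, so it is enough to show that two coefficients do not vanish.

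Section \ref{p} constructs convective waves from three resonant rolls. For travelling waves caused by spatial resonance, cf.\ Proctor and Jones \cite{PJ}. Section \ref{H} treats the homogenization of the induction equation. The nonlinear problem is solved in Section \ref{a}.

\section{Preliminaries -- convective waves}\label{p}

It is convenient to solve (\ref{i1}--\ref{i5}) in the layer $0<z<N\pi$, $N\in\mathbb N$, with a number $R$ in place of $\Ra$. With $h=N\pi$, the functions $(hu,h^{-1}\theta,hB)(h^2t,hx,hz)$ then solve the original problem with the same $\sigma$, $\eta$ and with
\begin{equation}\label{p1}
\Ra=R(N\pi)^4.
\end{equation}
We extend $u_h,B_h$ evenly and $w,\theta,B_z$ oddly across the plates, so that all fields are periodic in three directions. A solution for $N=1$ is thus a solution for every $N$. In this section $B=0$, and the waves are constructed for $N=1$.

\subsection{Linear theory}

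For $y=(u,\theta)$, the equations read $\partial_ty=Ly+Q(y,y)$. In the scalar product given by $\|y\|^2=\av{|u|^2+R\sigma|\theta|^2}$, the operator $L$ is self--adjoint and $(Q(y,y),y)=0$.

Consider a Fourier mode with horizontal wave vector $k$ and vertical wave number $n$. Put $s=|k|^2$ and $\kappa=s+n^2$. If $s,n>0$, the eigenvalues of $L$ are $-\kappa$ and the two roots of
\begin{equation}\label{p2}
(\lambda+\kappa)(\sigma\lambda+\kappa)=Rs/\kappa .
\end{equation}
The smaller root is negative, and the larger has the sign of $Rs-\kappa^3$. If $s=0$ or $n=0$, only the negative eigenvalues $-\kappa$ and $-\kappa/\sigma$ can occur.

For large $R$, let $s_n$ be the largest root of $(s+n^2)^3=Rs$. Then
\begin{equation}\label{p3}
s_n=R^{1/2}-\tfrac32n^2-\tfrac38n^4R^{-1/2}-\tfrac12n^6R^{-1}+O(R^{-3/2}).
\end{equation}
We choose horizontal vectors with
\[
k_1+k_2+k_3=0,\qquad |k_j|^2=s_j\quad(j=1,2,3),
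\]
and use wave vectors in the lattice $\Lambda=\Z k_1+\Z k_2$. With $S_j=\sin jz$ and $\kappa_j=s_j+j^2$, the kernel of $L$ contains the rolls
\begin{equation}\label{p4}
u^j=\Big(\frac{ik_j}{s_j}S_j',\,S_j\Big)e^{ik_j\cdot x},\qquad \theta^j=\frac{S_j}{\kappa_j}e^{ik_j\cdot x}.
\end{equation}
We call a mode $(k,n)$ \emph{rational} if $k\in\Q k_1+\Q k_2$ and $n\in\Q$.

\begin{Lemma}\label{L1}
For all but countably many large $R$, the only rational modes with a zero eigenvalue are $(\pm k_j,j)$. For each such $R$ and all but countably many $\sigma$, no two non--zero eigenvalues of rational modes have sum zero.
\end{Lemma}

\begin{proof}
Fix $k=r_1k_1+r_2k_2\ne0$ and $n>0$. We have
\[
|k|^2=r_1(r_1-r_2)s_1+r_2(r_2-r_1)s_2+r_1r_2s_3=:\sum_j b_js_j .
\]
The function $\kappa^3-R|k|^2$ is analytic in $R$. Suppose that it vanishes identically. Since $|k|\to\infty$ with $R$, we get $|k|^2=s_n$ for large $R$. By \eqref{p3}, $\sum_jb_jj^{2i}=n^{2i}$ for $i=0,1,2,3$. Vandermonde's determinant shows that $n\in\{1,2,3\}$, that $b_n=1$, and that the other $b_j$ vanish. Hence $k=\pm k_n$. As there are countably many rational modes, the first claim follows.

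A positive eigenvalue $\lambda$ determines $\sigma$ by
\[
\sigma=\varrho(\lambda):=\frac{Rs/\kappa-\kappa(\lambda+\kappa)}{\lambda(\lambda+\kappa)},
\]
and $\varrho$ has a pole at $-\kappa<0$. If $-\lambda$ is an eigenvalue of a mode with data $\tilde s,\tilde\kappa$, then $\lambda=\tilde\kappa$ or $\varrho(\lambda)=\tilde\varrho(-\lambda)$. The rational function $\tilde\varrho(-\lambda)$ has no negative pole. Thus each pair of modes excludes only finitely many $\sigma$.
\end{proof}

Three finite Fourier computations will be made in the limit $R\to\infty$. Put $\ep=R^{-1/4}$. We orient the triangles so that $\ep k_j\to\hat k_j$, where $|\hat k_j|=1$ and $\hat k_j\cdot\hat k_l=-1/2$ for $j\ne l$. Whenever $j,l,m$ appear together, they form a cyclic permutation of $1,2,3$. We set
\begin{equation}\label{p5}
d_j=\av{S_j'S_lS_m},\qquad (d_1,d_2,d_3)=\tfrac14(1,2,-3),
\end{equation}
and
\begin{equation}\label{p6}
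a_0=\sum_j d_j\Big(\frac{m^2}{s_m}-\frac{l^2}{s_l}\Big)\frac{k_j}{s_j\kappa_j^2}.
\end{equation}
This vector is non--zero for large $R$, because
\begin{equation}\label{p7}
4\ep^{-7}a_0\to5\hat k_1-16\hat k_2-9\hat k_3=7(2\hat k_1-\hat k_2).
\end{equation}

\subsection{Amplitude equations}

Fix $\sigma$ and a large $R$ as in the first part of Lemma \ref{L1}. We now let the lengths $|k_j|$ vary slightly. A linear change of variables keeps the function spaces fixed. The larger eigenvalue $\lambda_j$ of the mode $(k_j,j)$ has non--zero derivative with respect to $|k_j|$, so we may take $\lambda_1,\lambda_2,\lambda_3$ as parameters. Let $\varphi_j$ be the corresponding unit eigenfunctions, chosen as positive multiples of \eqref{p4} when $\lambda_j=0$.

We use the equivariant centre manifold theorem with parameters, in its Hilbert space form \cite[Chapters 2, 3]{HI}. It provides a locally invariant manifold, of any prescribed finite smoothness, on which $y=2\re\sum A_j\varphi_j+O(|A|^2)$. Horizontal translations and the rotation $x\mapsto-x$ force the reduced system to have the form
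\begin{equation}\label{p8}
\dot A_j=\lambda_jA_j+c_j\overline{A_lA_m}-A_j\sum_i g_{ji}|A_i|^2+O(|A|^4).
\end{equation}
Its coefficients are real and depend smoothly on the parameters.

\begin{Lemma}\label{L2}
Let $R$ be large enough and $\lambda_1=\lambda_2=\lambda_3=0$. Then $\sum_jc_j=0$, $c_1c_2c_3\ne0$ and $\sum_{i,j}g_{ji}>0$.
\end{Lemma}

\begin{proof}
Let $y_1$ and $y_2$ be the parts of $y$ that are linear and quadratic in $A$. Then $-Ly_2$ is the projection of $Q(y_1,y_1)$ onto $(\ker L)^\perp$. The terms of degree three and four in the identity $\frac12\frac{d}{dt}\|y\|^2=(Ly,y)$ give $\sum c_j=0$ and
\begin{equation}\label{p9}
-2\sum_{i,j}g_{ji}|A_i|^2|A_j|^2=(Ly_2,y_2)=\sum_{\lambda\ne0}\frac{|Q_\lambda|^2}{\lambda}.
\end{equation}
Here $Q_\lambda$ are the coefficients of $Q(y_1,y_1)$ in an orthonormal eigenbasis.

As $R\to\infty$, the horizontal velocities in \eqref{p4} drop out of the scalar product, and $R^{1/2}\theta^j-w^j\to0$. Moreover,
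\[
u^l\cdot\nabla w^m+u^m\cdot\nabla w^l=\Big(\tfrac32(S_lS_m)'+o(1)\Big)e^{-ik_j\cdot x}.
\]
Projecting on $S_j$, we see that $(c_j)$ tends to a positive multiple of $(d_j)$.

Now take $|A_j|=1$ in \eqref{p9}. The horizontal wave vectors $0$, $\pm2k_j$ and $\pm(k_l-k_m)$ carry only negative eigenvalues. The remaining modes are $(\pm k_j,|l\pm m|)$. Among them, only $(\pm k_3,1)$ has a positive eigenvalue.

For the modes $(k_j,n)=(k_1,5),(k_2,4),(k_3,1)$, the larger root of \eqref{p2} tends to $3(j^2-n^2)/(1+\sigma)$. The corresponding $|Q_\lambda|^2$ tends to $Cn^2$, with the same $C>0$ in all three cases. The joint contribution of these modes therefore tends to a positive multiple of
\[
-\tfrac{25}{24}-\tfrac{16}{12}+\tfrac18<0 .
\]
All other terms on the right of \eqref{p9} are non--positive.
\end{proof}

\subsection{Travelling waves}

\begin{Proposition}\label{P1}
For $0<\delta<\delta_0$ there are convective waves $y_\delta$, with speed $v$ and lattice generated by $k_j(\delta)=k_j+O(\delta)$, which depend analytically on $\delta$ and have the following properties.
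\begin{enumerate}
\item[(i)] In every Sobolev norm, $y_\delta=2\re\sum A_j\varphi_j+O(\delta^2)$. The ratios $|A_j|/\delta$ have positive limits as $\delta\to0$, and $\arg(A_1A_2A_3)=\pi/4$.
\item[(ii)] $v=\delta v_0+O(\delta^2)$, where $v_0\cdot a_0\ne0$.
\item[(iii)] In the moving frame, the linearization at $y_\delta$ has six eigenvalues near zero. Two are zeros due to translations. The other four are non--zero, and no two of them have sum zero.
\end{enumerate}
The construction is continuous and uniform under small changes of $(\sigma,R)$.
\end{Proposition}

\begin{proof}
Put $A_j=\delta e^{\xi_j+i\phi_j}$, $\Phi=\sum\phi_j$, $\lambda_j=\delta\ell_j$ and $\mu_j=c_je^{\xi_1+\xi_2+\xi_3-2\xi_j}$. In the time variable $\delta t$, system \eqref{p8} becomes
\begin{equation}\label{p10}
\xi_j'=\ell_j+\mu_j\cos\Phi-\delta\sum_ig_{ji}e^{2\xi_i}+O(\delta^2),\qquad
\phi_j'=-\mu_j\sin\Phi+O(\delta^2).
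\end{equation}
The right--hand sides involve the phases only through $\Phi$. Equilibria of the system for $(\xi,\Phi)$ are travelling waves, with speed given by $k_j\cdot v=-\delta\phi_j'$.

Set $\Phi=\pi/4$. At $\delta=0$ the equilibrium conditions are $\sum\mu_j=0$ and $\ell_j=-\mu_j/\sqrt2$, and we have $k_j\cdot v_0=\mu_j/\sqrt2$. By Lemma \ref{L2}, $\xi=0$ satisfies $\sum\mu_j=0$, and $\xi\mapsto\mu$ is a local diffeomorphism. We can therefore choose $\xi$ near $0$ so that
\[
\sum_j\mu_j=0,\qquad v_0\cdot a_0\ne0,\qquad g:=\sum_{i,j}g_{ji}e^{2\xi_i}>0 .
\]
Keep $\xi_1$, $\xi_2$ and $\Phi$ fixed. Since $\partial_{\xi_3}\sum\mu_j=-2\mu_3\ne0$, the implicit function theorem determines $\xi_3$ and $\ell$ for small $\delta$. This proves (i) and (ii).

The equation for the wave profile is analytic in the profile, the speed and the lattice. Prescribe $A_1>0$, $A_2>0$ and $\arg A_3$ as above. For small $\delta>0$, the derivative in the remaining unknowns is invertible, because this holds on the centre manifold and the rest of the spectrum stays away from zero. Hence the branch is analytic for $\delta>0$.

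At $\delta=0$, the linearization of the system for $(\xi,\Phi)$ is
\[
\tilde\xi_j'=\frac{\mu_j}{\sqrt2}\Big(\sum_i\tilde\xi_i-2\tilde\xi_j-\tilde\Phi\Big),\qquad
\tilde\Phi'=\sqrt2\sum_j\mu_j\tilde\xi_j .
\]
Its characteristic polynomial is
\[
\zeta\big(\zeta^3+|\mu|^2\zeta-4\sqrt2\,\mu_1\mu_2\mu_3\big).
\]
The roots of the cubic factor are non--zero and add up to zero. Consequently no two of them have sum zero.

The simple root $0$ has the eigenvector $(1,1,1,1)$. To follow it, let $I=\sum\xi_j+\log\sin\Phi$. By \eqref{p10},
\[
I'=\sum_j\ell_j-\delta\sum_{i,j}g_{ji}e^{2\xi_i}+O(\delta^2).
\]
We differentiate this identity at the equilibrium, in the direction of the perturbed eigenvector. This gives $(4+o(1))\zeta=-2\delta g+O(\delta^2)$. Thus the fourth eigenvalue is non--zero and small compared with the other three, and (iii) follows.

Finally, all the conditions used are open in $(\sigma,R)$. This includes the absence of further neutral modes in $\Lambda\times\Z$.
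\end{proof}

\section{Homogenization}\label{H}

Let $u$ be the velocity of $y_\delta$. In the moving frame, the induction equation is governed by the operator
\[
\mathcal MB=\eta\Delta B+v\cdot\nabla B+\curl(u\times B).
\]
We consider solenoidal Bloch waves
\begin{equation}\label{H1}
B=e^{iK\cdot(x,z)}(H+b),
\end{equation}
where $H\in\mathbb C^3$, and $b$ has zero mean and frequencies $q\in\Lambda\times\Z$. We take $K=(K_h,K_z)$ of minimal length in its class modulo $\Lambda\times\Z$, so that $|q+K|\ge|q|/2$. If $K=0$, we require $H=0$.

\begin{Proposition}\label{P2}
Let $R$ be large enough and let $\eta>0$. There is $\delta_1\in(0,\delta_0)$ such that for $0<\delta\le\delta_1$:
\begin{enumerate}
\item[(i)] zero is not an eigenvalue of $\mathcal M$ for any $K$;
\item[(ii)] for some $K$ with $0<K_z<1/2$, the operator $\mathcal M$ has an eigenvalue with positive real part.
\end{enumerate}
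The number $\delta_1$ is uniform under small changes of $(\sigma,\eta,R)$.
\end{Proposition}

The proof occupies the four subsections below. Constants may depend on $\sigma$, $\eta$ and $R$.

\subsection{Effective equation}

Put $Tb=(\nabla+iK)\times(u\times b)$. Let $G$ be the Fourier multiplier that vanishes at $q=0$ and otherwise equals
\[
\big(\lambda+\eta|q+K|^2-iv\cdot(q+K)\big)^{-1}.
\]
For $\lambda$ in a fixed small disc about zero, $GT$ has norm $O(\delta)$ in $L^2$. The non--zero frequencies of the equation $\mathcal MB=\lambda B$ therefore give $b=\sum_{r\ge1}(GT)^rH$. This part of \eqref{H1} is automatically solenoidal. For $K\neq0$, the eigenvalue problem is thus equivalent to
\begin{equation}\label{H2}
\lambda H=(iv\cdot K-\eta|K|^2)H+iK\times\E(K,\lambda)H,\qquad K\cdot H=0,\quad H\ne0,
\end{equation}
where
\begin{equation}\label{H3}
\E(K,\lambda)H=\sum_{r\ge1}\av{u\times(GT)^rH}.
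\end{equation}
For $K=0$ there is no eigenvalue in the disc.

The matrix $\E$ is smooth in $K$ and holomorphic in $\lambda$. It is $O(\delta^2)$, together with its derivatives. Since $u$ is real and invariant under the reflection $J={\rm diag}(1,1,-1)$,
\begin{equation}\label{H4}
\E(-K,\bar\lambda)=\overline{\E(K,\lambda)},\qquad \E(JK,\lambda)=-J\E(K,\lambda)J .
\end{equation}
In particular, the tensor $\alpha=\E(0,0)$ has the form
\begin{equation}\label{H5}
\alpha H=\gamma\times H+H_z\,a+(a\cdot H)e_z ,
\end{equation}
with real horizontal vectors $\gamma$ and $a$.

Write $K=|K|(e\sin\vartheta+e_z\cos\vartheta)$, where $e$ is a horizontal unit vector and $0\le\vartheta\le\pi$. The vectors $p=e\cos\vartheta-e_z\sin\vartheta$ and $\tau=e_z\times e$ form a basis of $K^\perp$. In this basis \eqref{H2} becomes
\begin{equation}\label{H6}
\lambda H=\big[i(v-\gamma)\cdot K-\eta|K|^2+i\mathcal N+\mathcal R\big]H,\qquad
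\mathcal N=|K_h|\begin{pmatrix}a\cdot\tau&0\\-2(a\cdot e)\cos\vartheta&-a\cdot\tau\end{pmatrix},
\end{equation}
where
\begin{equation}\label{H7}
|\mathcal R|\le C\delta^2|K|(|K|+|\lambda|),\qquad \mathcal R_{12}=-i|K|\,\tau\cdot\E(K,\lambda)\tau .
\end{equation}
The first order part of \eqref{H6} has purely imaginary eigenvalues. It can be a Jordan block when $e$ is parallel to $a$.

\subsection{First order coefficient}

We show that
\begin{equation}\label{H8}
a=C_1\delta^3a_0+O(\delta^4),\qquad C_1\ne0 .
\end{equation}
Write $u=2\re\sum U_ju^j+O(\delta^2)$, with $u^j$ as in \eqref{p4}. Each $U_j$ is a positive multiple of $A_j$. Hence the real and imaginary parts of $U_1U_2U_3$ are both of exact order $\delta^3$.

For $H\perp K$ and $\lambda=0$, the term $r=1$ of \eqref{H3} equals
\begin{equation}\label{H9}
\sum_{q\ne0}\frac{\chi(q)(q\cdot H)\,q-i\,(K\cdot\hat u(q))\,\overline{\hat u(q)}\times H}{\eta|q+K|^2-iv\cdot(q+K)},
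\qquad\mbox{where}\quad i\,\overline{\hat u(q)}\times\hat u(q)=\chi(q)\,q .
\end{equation}
The function $\chi$ is real and even. Each Fourier coefficient of a roll is a complex multiple of a real vector, so $\chi=O(\delta^3)$. At $K=0$, the matrix given by \eqref{H9} is symmetric.

Up to $O(\delta^4)$, the term $r=2$ may be evaluated with $v=0$. For $K=0$, integration by parts gives
\[
H'\cdot\av{u\times(GT)^2H}=-\av{(u\times GTH)\cdot GTH'},
\]
which is antisymmetric in $H$ and $H'$. The terms with $r\ge3$ are $O(\delta^4)$. Consequently
\begin{equation}\label{H10}
a=\eta^{-1}\av{u\times(-\Delta)^{-1}\partial_zu}+O(\delta^4).
\end{equation}

At order $\delta^3$, the only contributions to \eqref{H10} pair the roll $u^j$ with the velocity along its axis $\tau_j=e_z\times k_j/|k_j|$ in the same Fourier mode. This velocity is driven by the other two rolls. Using $\tau_j\cdot k_m=-\tau_j\cdot k_l$, we find
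\[
\tau_j\cdot\big(u^l\cdot\nabla u^m+u^m\cdot\nabla u^l\big)
=i(\tau_j\cdot k_l)\Big(\frac{m^2}{s_m}-\frac{l^2}{s_l}\Big)S_lS_m\,e^{-ik_j\cdot x}.
\]
Neither the pressure nor the buoyancy acts on this component. To leading order, the axial velocity $V_j$ is therefore obtained by projecting the last expression on $\cos jz$, multiplying by $-U_lU_m/\kappa_j$, and adding the complex conjugate. Its contribution to \eqref{H10} is
\[
\frac{2\av{V_j\,\partial_zw}}{\eta\kappa_j}\,\frac{k_j}{|k_j|}.
\]
We sum over $j$ and note that $|k_j|\,\tau_j\cdot k_l=e_z\cdot(k_1\times k_2)$. The result is
\[
a=4\eta^{-1}\im(U_1U_2U_3)\,\big(e_z\cdot(k_1\times k_2)\big)\,a_0+O(\delta^4),
\]
which is \eqref{H8}.

\subsection{Second order coefficient}

In this subsection $e=a/|a|$ and $\tau=e_z\times e$. By \eqref{H4}, the function $\tau\cdot\E\tau$ is odd in $K_z$, and
\begin{equation}\label{H11}
\tau\cdot\E(K,\lambda)\tau=i\beta K_z+O\big(|K|(|K|+|\lambda|)\big),\qquad\beta\in\R .
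\end{equation}
We show that, for large $R$,
\begin{equation}\label{H12}
\beta=C_2\delta^3+O(\delta^4),\qquad C_2\ne0 .
\end{equation}

Take $K=K_ze_z$, $\lambda=0$ and $H=\tau$. The second part of the numerator in \eqref{H9} is orthogonal to $\tau$. Up to $O(\delta^4)$, the first part contributes $\eta^{-1}\sum\chi(q)(q\cdot\tau)^2|q+K|^{-2}$, which is even in $K$. Thus $C_2$ comes only from the term $r=2$, evaluated on the three rolls with $v=0$. This term is a sum over the six orderings of $u^1,u^2,u^3$ and the six orderings of their conjugates.

We compute its limit as $R\to\infty$. Divide the horizontal coordinates, and the horizontal components of all vector fields, by $\ep$. This preserves the expression $B\cdot\nabla u-u\cdot\nabla B$. The rolls tend to $(i\hat k_jS_j',S_j)e^{i\hat k_j\cdot x}$. The multiplier $G$ acts only on modes with horizontal wave vector $\pm k_j$. On these modes $\eta\ep^{-2}G\to1$, and its $K_z$--derivative tends to zero.

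Write $\mathcal H(z)=e^{iK_zz}\tau$, $h_j=\hat k_j\cdot\mathcal H$ and $\Gamma_j=\hat k_j\otimes\hat k_j$. We omit the horizontal exponentials. The first roll turns $\mathcal H$ into
\[
b^1_h=-\hat k_1h_1S_1'-S_1\mathcal H',\qquad b^1_z=ih_1S_1 .
\]
The second roll turns $b^1$ into
\begin{align*}
b^2_h&=-\hat k_2(\hat k_2\cdot b^1_h)S_2'+i\hat k_2S_2''b^1_z-\tfrac12S_2'b_h^1-S_2(b^1_h)',\\
b^2_z&=i(\hat k_2\cdot b^1_h)S_2+\tfrac12S_2'b^1_z-S_2(b^1_z)'.
\end{align*}
The terms linear in $K_z$ are those containing $\mathcal H'$. In $b^2_h$ and $b^2_z$ they are, respectively,
\[
\big(S_1'S_2\Gamma_1+S_1S_2'\Gamma_2+S_1'S_2+\tfrac12S_1S_2'\big)\mathcal H'\qquad\mbox{and}\qquad iS_1S_2h_3' .
\]
Next, $\tau\cdot(u\times b^2)=e\cdot(wb^2_h-u_hb^2_z)$. We insert the third roll for $u$ and average the coefficients in $z$. The scalar multiples of $\mathcal H'$ disappear because $e\perp\tau$. What remains is
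\[
iK_z\,e\cdot D\tau,\qquad D=d_1\Gamma_1+d_2\Gamma_2+d_3\Gamma_3 .
\]
This expression is the same for every ordering and for the conjugate rolls. Hence
\[
\beta=12\,\eta^{-2}\ep^4\re(U_1U_2U_3)\,\big(e\cdot D\tau+o(1)\big)+O(\delta^4),
\]
where $o(1)$ refers to $R\to\infty$.

By \eqref{H8} and \eqref{p7}, the limiting direction of $e$ is that of $\pm(2\hat k_1-\hat k_2)$. The matrix $D$ is symmetric, and
\[
4D(2\hat k_1-\hat k_2)=\tfrac52\hat k_1-4\hat k_2+\tfrac32\hat k_3=\hat k_1-\tfrac{11}2\hat k_2
\]
is not parallel to $2\hat k_1-\hat k_2$. Therefore $e\cdot D\tau$ has a non--zero limit, and \eqref{H12} follows.

\subsection{Eigenvalues}

We first prove part (i) of Proposition \ref{P2}. Suppose that \eqref{H6} holds with $\lambda=0$ and $K\ne0$. Then
\[
|v\cdot K|+\eta|K|^2\le C\delta^2\big(|K_h|+|K|^2\big).
\]
For small $\delta$ this forces $K_h\ne0$ and $|v_0\cdot e|\le C\delta$. Thus $\tau$ is close to $\pm v_0/|v_0|$. Since $v_0\cdot a_0\ne0$, relation \eqref{H8} gives $|a\cdot\tau|\ge|a|/C$.

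It follows that $\mathcal N$ has real eigenvalues and is diagonalized by a matrix with bounded condition number. By \eqref{H7}, all eigenvalues of the bracket in \eqref{H6} then have real part at most $(-\eta+C\delta^2)|K|^2<0$. This is a contradiction.

For part (ii), fix $\delta$ so small that $a\ne0$ and $\beta\ne0$. Take $e=a/|a|$, $\vartheta=\pi/4$ and $|K|=\rho$, and write
\[
\lambda=i(v-\gamma)\cdot K+\rho^{3/2}\zeta .
\]
By \eqref{H7} and \eqref{H11}, equation \eqref{H6} reads
\[
\rho^{3/2}\zeta H=\begin{pmatrix}O(\rho^2)&\beta\rho^2/\sqrt2+O(\rho^3)\\-i|a|\rho+O(\rho^2)&O(\rho^2)\end{pmatrix}H .
\]
The error terms are holomorphic in $\zeta$ and uniform for bounded $\zeta$. A solution $H\ne0$ exists precisely when
\[
\zeta^2+i|a|\beta/\sqrt2+O(\rho^{1/2})=0 .
\]
The limit equation has a root with positive real part. By Rouch\'e's theorem, such a root persists for small $\rho>0$. Proposition \ref{P2} is proved.

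\section{The nonlinear problem}\label{a}

\subsection{Choice of the periods}

Fix $(\sigma_0,\eta_0)$, and choose $R_0$ and $\delta_1$ as in Sections \ref{p} and \ref{H}. At $\delta=\delta_1$, the unstable eigenvalue persists under small changes of $(\sigma,\eta,R)$ and of the coordinates of $K$ in the basis $k_1,k_2,e_z$. Hence there are a neighbourhood $\mathcal O$ of $(\sigma_0,\eta_0)$, an open interval $\mathcal I\ni R_0$, and integers $M$, $N_0$ with the following property. For every $(\sigma,\eta,R)\in\mathcal O\times\mathcal I$ and every $N\ge N_0$, there is a growing Bloch wave $B$ with
\[
K\in M^{-1}\Lambda\times N^{-1}\Z,\qquad 0<K_z<1/2 .
\]

From now on, the layer has depth $N\pi$ and the horizontal wave vectors lie in $M^{-1}\Lambda$. The field $B+JB(J\,\cdot)$ is an eigenfunction with the same eigenvalue. It is non--zero, since $K$ and $JK$ are different modulo $\Lambda\times\Z$. It has zero mean and satisfies the boundary conditions. Thus $y_{\delta_1}$ is a kinematic dynamo.

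The intervals $(N\pi)^4\mathcal I$, $N\ge N_0$, cover a half--line, and finitely many sets $\mathcal O$ cover $\mathcal K$. In view of \eqref{p1}, this proves Theorem \ref{T1}(a).

\subsection{Exclusion of resonances}

We call an operator \emph{resonant} if both $\lambda$ and $-\lambda$ are eigenvalues for some $\lambda\in\mathbb C$, possibly zero. A real operator with an eigenvalue on the imaginary axis is resonant.

\begin{Lemma}\label{L3}
Let $L_s$ be an analytic family of operators with a fixed domain and compact resolvent, where $s$ ranges over an open interval. Suppose that the spectra lie, locally uniformly in $s$, in a set $\{\re\lambda\le C-|\im\lambda|\}$. Then the set of $s$ for which $L_s$ is resonant is either discrete or the whole interval.
\end{Lemma}

\begin{proof}
Only eigenvalues with $\re\lambda\ge-C$ matter. Near a given $s$, choose $C'>C$ so that the line $\re\lambda=-C'$ contains no eigenvalue. The part of $L_s$ to the right of this line is represented by an analytic matrix $T_s$. Resonance is equivalent to the analytic equation $\det(T_s\otimes 1+1\otimes T_s)=0$. The claim follows by connectedness.
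\end{proof}

Fix $N\ge N_0$. Let $L_\delta$ be the linearization of \eqref{i1}, \eqref{i2} at $y_\delta$ in the moving frame. We take it on the large period cell, and modulo the two translation modes. Let $\mathcal M_{\delta,\eta}$ be the induction operator on the same cell, subject to the boundary and flux conditions. Lemma \ref{L3} applies to both families.

Let $R$ and $\sigma$ lie outside the countable sets of Lemma \ref{L1}. As $\delta\to0$, the eigenvalues of $L_\delta$ in any bounded set approach those of $L$. Exactly four of them tend to zero, and they are described in Proposition \ref{P1}(iii). Hence $L_\delta$ is not resonant for small $\delta$, and the set
\[
\mathcal Z=\{\delta\in(0,\delta_0): L_\delta\mbox{ is resonant}\}
\]
is discrete. It does not depend on $\eta$.

By the energy estimate, the spectrum of $\mathcal M_{\delta,\eta}$ lies in the open left half--plane whenever $\|u\|_{L^\infty}/\eta$ is small. Lemma \ref{L3} shows that, for each $\delta\in\mathcal Z$, the operator $\mathcal M_{\delta,\eta}$ is resonant only for a discrete set of $\eta$. We fix $\eta$ outside the countable union of these sets.

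For this $\eta$, the same lemma shows that $\mathcal M_{\delta,\eta}$ is resonant only for a discrete set of $\delta$. Put
\[
\delta_*=\inf\{\delta:\ \mathcal M_{\delta,\eta}\mbox{ has an eigenvalue with positive real part}\}\in(0,\delta_1).
\]
We arrive at the following situation.
\begin{enumerate}
\item[(1)] For $\delta<\delta_*$ close to $\delta_*$, the spectrum of $\mathcal M_{\delta,\eta}$ lies in the open left half--plane. For $\delta>\delta_*$ close to $\delta_*$, it avoids the imaginary axis and meets the open right half--plane.
\item[(2)] The operator $\mathcal M_{\delta_*,\eta}$ has eigenvalues on the imaginary axis. By Proposition \ref{P2}(i), none of them is zero.
\item[(3)] By the choice of $\eta$, we have $\delta_*\notin\mathcal Z$. Thus $L_{\delta_*}$ has no eigenvalue on the imaginary axis.
\end{enumerate}

\subsection{Bifurcation of the magnetic field}

We use a form of the Hopf theorem that requires neither simple eigenvalues nor transversality, see Chow, Mallet-Paret and Yorke \cite{CMY} and Ize \cite{Iz}.

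\medskip\noindent
\emph{Let $\dot X=f(X,\delta)$ be a $C^2$ system in $\R^d$ with $f(0,\delta)=0$, and let $D_Xf(0,\delta_*)$ be invertible. For $\delta\neq\delta_*$ near $\delta_*$, suppose that $D_Xf(0,\delta)$ is hyperbolic, and that it is stable for $\delta<\delta_*$ and unstable for $\delta>\delta_*$. Then there are non--constant periodic solutions $X_n$, with parameters $\delta_n\to\delta_*$, such that $\sup_t|X_n(t)|\to0$.}

\medskip
We first remove the translations. Write the full system as $\partial_tY=\mathcal F(Y)$, where $Y=(u,\theta,B)$, and let $Y_\delta=(y_\delta,0)$. Let $\Sigma_\delta$ be the affine space of those $Y$ for which $Y-Y_\delta$ is orthogonal to $\partial_{x_1}Y_\delta$ and $\partial_{x_2}Y_\delta$. These two vectors are linearly independent. For $Y\in\Sigma_\delta$ near $Y_\delta$, there is therefore a unique $V(Y)\in\R^2$ such that the right--hand side of
\begin{equation}\label{a1}
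\partial_tY=\mathcal F(Y)+V(Y)\cdot\nabla_xY
\end{equation}
is tangent to $\Sigma_\delta$.

The point $Y_\delta$ is an equilibrium of \eqref{a1}, with $V(Y_\delta)=v$. Since the Lorentz force is quadratic in $B$, the linearization there is $L_\delta\oplus\mathcal M_{\delta,\eta}$. We identify the spaces $\Sigma_\delta$ for $\delta$ near $\delta_*$. The right--hand side of \eqref{a1} is then a smooth map from $H^2$ to $L^2$ with sectorial linearization, and the centre manifold theorem applies at $\delta_*$.

By (1)--(3), the reduced system satisfies the hypotheses of the Hopf theorem. We obtain non--constant periodic solutions of \eqref{a1} that stay arbitrarily close to $Y_\delta$, with $\delta$ arbitrarily close to $\delta_*$. They are smooth by parabolic regularity. Varying $\delta$ changes the horizontal periods, but it does not change $\sigma$, $\eta$ or $R$.

Suppose that the magnetic field of such a solution vanishes at some time. By uniqueness for the linear induction equation and by periodicity, it then vanishes for all times. The solution is therefore a small non--constant periodic orbit of the non--magnetic system. This is impossible, because by (3) the equilibrium of that system is hyperbolic, uniformly for $\delta$ near $\delta_*$. Thus $\av{|B(t)|^2}$ is positive and periodic, and
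\[
Y\Big(t,\ x-\int_0^tV(Y(s))\,{\rm d}s,\ z\Big)
\]
is a self--sustained dynamo.

Finally, let $\mathcal G$ be the set of triples $(\sigma,\eta,\Ra)$ that admit a self--sustained dynamo. It is a countable union of compact sets, hence measurable. To see this, one bounds a Sobolev norm of the solution and restricts the parameters, the lattice, $T$, $x_0$ and the minimum in \eqref{i6} to compact ranges.

We have shown that $(\sigma,\eta,R(N\pi)^4)\in\mathcal G$ for all $N\ge N_0$ and $(\sigma,\eta,R)\in\mathcal O\times\mathcal I$, after excluding successively countably many values of $R$, of $\sigma$ and of $\eta$. By Fubini's theorem, $\mathcal G$ contains almost every point of $\mathcal O\times(N\pi)^4\mathcal I$. The covering argument used for part (a) now gives part (b), which completes the proof of Theorem \ref{T1}.

\end{document}
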